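\documentclass[a4paper]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amsthm,amssymb}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ad}{\mathbb{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\kb}{\bar{k}}
\newcommand{\Xb}{\bar{X}}
\newcommand{\Yb}{\bar{Y}}
\newcommand{\HH}{\mathrm{H}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
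\numberwithin{equation}{section}

\title{The Brauer group of a general surface in a family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, over a number field, almost all surfaces of any given
degree in $\P^3$ have only constant Brauer classes, and that in any
family of K3 surfaces over an open subset of projective space almost
all fibres have the same Brauer group modulo constants.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the Brauer groups of the fibres $X_t$,
$t \in U(k)$, of a smooth projective morphism
\begin{equation} \label{eq:family}
f \colon \X \to U .
\end{equation}
Here $k$ is a number field, $U$ is a non-empty open subset of $\P^N_k$
with $N \ge 1$, and the fibres are geometrically connected.  The
example to keep in mind is the family of all smooth quartic surfaces.
Hilbert's irreducibility theorem controls the $\ell$-primary part of
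$\Br X_t$ for one prime $\ell$ at a time.  When there are
transcendental classes, infinitely many primes must be handled at
once, and a union of infinitely many thin sets can be all of $U(k)$.

Let $H$ be the usual height on $\P^N(k)$ relative to $k$, so that the
number of $t \in U(k)$ with $H(t) \le B$ has order of magnitude
$B^{N+1}$.  We say that a property holds for \emph{almost all} $t$ if,
for every $\epsilon > 0$, it fails for only $O(B^{N+1/2+\epsilon})$ of
these points.

Fix an algebraic closure $\kb \subset \CC$ and a point $u \in U(\kb)$.
Let $\Pi$ be the \'etale fundamental group of $U$ and $\Gamma$ the
topological fundamental group of $U(\CC)$, both based at $u$.  Write
$\mu = \Q/\Z(1)$ for the sheaf of all roots of unity, and put
\[
A = \HH^2(\X_u, \mu), \qquad
\Lambda = \HH^2(\X_u(\CC), \Z(1)) / \text{torsion}, \qquad
V = \Lambda / \Lambda^\Gamma .
\]
A point $t \in U(k)$, together with a path from $u$ to $t$, gives a
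section of $\Pi \to \Gal(\kb/k)$, whose image we call $G_t$.  The
Galois-invariant part of $\HH^2(\Xb_t,\mu)$ is then $A^{G_t}$, and it
always contains $A^\Pi$.

\begin{theorem} \label{thm:main}
Suppose that the family~\eqref{eq:family} satisfies at least one of
the following conditions:
\begin{enumerate}
\item \label{it:mon} some element of $\Gamma$ fixes no non-zero vector
  of $V$;
\item \label{it:k3} the fibres of $f$ are K3 surfaces.
\end{enumerate}
Then $A^{G_t} = A^\Pi$ for almost all $t \in U(k)$.
\end{theorem}

The first case leads to a Lefschetz theorem for the Brauer group, in a
dimension where the corresponding geometric statement is false.

\begin{theorem} \label{thm:lef}
Let $Y \subset \P^N_k$ be a smooth, projective, geometrically
connected threefold.  For almost all hyperplane sections $X$ of $Y$,
the restriction map $\Br Y \to \Br X$ is an isomorphism.

In particular, for every $d$, almost all surfaces $X \subset \P^3_k$
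of degree $d$ have $\Br X = \Br k$.  On these surfaces there is no
Brauer--Manin obstruction to the Hasse principle or to weak
approximation.
\end{theorem}

The second case needs no assumption on the Picard number or on the
monodromy.  We write $\Br_0 X$ for the image of $\Br k$ in $\Br X$.

\begin{theorem} \label{thm:k3}
Suppose that the fibres of $f$ are K3 surfaces, and let $\Delta$ be
the quotient of $A^\Pi$ by its maximal divisible subgroup.  Then
$\Delta$ is finite, and $\Br X_t / \Br_0 X_t \cong \Delta$ for almost
all $t$.  Moreover, for every $s > 0$ and $\epsilon > 0$,
\[
\sum_{\substack{t \in U(k) \\ H(t) \le B}} |\Br X_t / \Br_0 X_t|^s
= |\Delta|^s \, \#\{ t \in U(k) : H(t) \le B \}
+ O(B^{N+1/2+\epsilon}) .
\]
\end{theorem}

\begin{remark}
The proportion of quartic surfaces over $\Q$ which are everywhere
locally soluble tends to a positive limit~\cite[Theorem~3.6]{PV}.
Skorobogatov has conjectured that the Brauer--Manin obstruction is the
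only one on K3 surfaces.  By Theorem~\ref{thm:lef}, this conjecture
implies that the proportion with a rational point tends to the same
limit.
\end{remark}

The plan of first bounding the troublesome primes and then sieving for
each of them is due to Duke~\cite{Duke}, and was developed for abelian
varieties in~\cite{LSTX,Zywina}.  In case~(\ref{it:k3}) the bound
comes from the Kuga--Satake construction and a theorem of Masser and
W\"ustholz, a combination used for K3 surfaces of degree two by
Hassett, Kresch and Tschinkel~\cite{HKT}.  We add two things.  One is
a form of Hilbert irreducibility for $V/\ell V$ which is polynomially
uniform in $\ell$ and holds whatever the monodromy.  The other is a
bound for $\ell$ in case~(\ref{it:mon}), where no abelian variety is
available.  We do not know whether Theorem~\ref{thm:main} holds when
neither condition is satisfied.

\subsection{Background}

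Let $X$ be a smooth, projective, geometrically connected variety over
$k$, and write $\Xb = X \times_k \kb$.  The Brauer group
$\Br X = \HH^2(X,\mathbb{G}_m)$ is a torsion group, and the Kummer
sequence gives an exact sequence
\begin{equation} \label{eq:kummer}
0 \to \Pic X \otimes \Q/\Z \to \HH^2(X,\mu) \to \Br X \to 0 .
\end{equation}
The same holds for $\Xb$.  The kernel of $\Br X \to \Br \Xb$ is
denoted by $\Br_1 X$, and classes outside it are called
\emph{transcendental}.  Summing local invariants pairs $\Br X$ with
the adelic points $X(\ad_k)$, and rational points pair to zero with
every class.  The resulting constraint on $X(k)$ is the Brauer--Manin
obstruction.  It is vacuous if $\Br X = \Br_0 X$.

Poonen and Voloch~\cite{PV} studied this obstruction for random
hypersurfaces.  In dimension at least three every smooth hypersurface
has $\Br X = \Br k$, as Colliot-Th\'el\`ene shows in an appendix to
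their article.  Cubic surfaces have no transcendental classes, and
Hilbert's theorem suffices for them.  Neither argument applies to
surfaces of degree at least four.  The same difficulty is visible in
the general theorems of Bright, Browning and Loughran~\cite{BBL} and
of Bright~\cite{Bright18} on the obstruction in families, which assume
that the geometric generic fibre has trivial Brauer group.

For a K3 surface, $\Br X / \Br_0 X$ is finite by Skorobogatov and
Zarhin~\cite{SZ}.  V\'arilly-Alvarado~\cite{VA} conjectured that its
order is bounded in terms of $[k:\Q]$ and the lattice $\Pic \Xb$;
Theorem~\ref{thm:k3} gives boundedness on average in families.
Cadoret and Charles~\cite{CC} bound the $\ell$-primary part in
one-parameter families, for each fixed $\ell$.  The transcendental
group has been controlled at all primes in some isotrivial families,
where it can be computed explicitly: see~\cite{ISZ,Bright11,Santens}
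for diagonal quartics and~\cite{GLN} for diagonal K3 surfaces of
degree two.  The analogous question for the Picard number involves
only one prime, and was answered for complete intersections by
Terasoma~\cite{Terasoma}.

\subsection{Outline of the proof}

Call a prime $\ell$ \emph{exceptional} for $t$ if $A^{G_t}$ and
$A^\Pi$ have different $\ell$-primary parts.  We must show that almost
all $t$ have no exceptional prime.

Lemma~\ref{lem:uniform} shows that a given $\ell$ is exceptional for
only $O(\ell^C B^{N+1/2} \log B)$ points of height at most $B$.  The
proof counts points on covers of $U$ over finite fields.  The danger
is that a cover may be surjective on the points of most residue
fields, leaving nothing to sieve.  Lemma~\ref{lem:out} is used to rule
this out.

It remains to show that, for any $\eta > 0$, exceptional primes larger
than $B^\eta$ are rare.  Under condition~(\ref{it:mon}), almost every
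fibre has a place of small norm at which Frobenius does not have the
eigenvalue $1$ on $V$.  One such place bounds all the exceptional
primes (Lemma~\ref{lem:bound1}).  Under condition~(\ref{it:k3}) there
may be no such place, and we use the Kuga--Satake variety instead
(Lemma~\ref{lem:bound2}).

These steps occupy Section~\ref{sec:exc}.  Theorems~\ref{thm:lef}
and~\ref{thm:k3} are deduced in Section~\ref{sec:br}, and
Section~\ref{sec:eg} shows that two natural strengthenings of them are
false.

\section{The exceptional primes} \label{sec:exc}

Implied constants may depend on the family and on $\epsilon$ or
$\eta$, but not on $t$, $B$, or the varying primes and covers.  We
take $B \ge 2$.  The letter $\p$ denotes a prime of $k$, with residue
field $\F_\p$ of order $q$ and characteristic $p$.  We write $b$ for
the rank of $V$, and $A\{\ell\}$ for the $\ell$-primary part of $A$.

\begin{lemma} \label{lem:sieve}
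Let $T \subset \P^N(k)$, and let $\mathcal{P}$ be a set of primes of
$k$.  Suppose that, for each $\p \in \mathcal{P}$, the reduction of
$T$ misses at least $\omega_\p q^N$ points of $\P^N(\F_\p)$.  Then
\[
\#\{ t \in T : H(t) \le B \} \ll B^{N+1} \Big/ \sum_{\mathfrak{a}}
\prod_{\p \mid \mathfrak{a}} \frac{\omega_\p}{2} ,
\]
where $\mathfrak{a}$ runs over the squarefree products of primes in
$\mathcal{P}$ having norm at most $B^{1/2}$.
\end{lemma}

\begin{proof}
A point of height at most $B$ has integral coordinates whose
conjugates are all $O(B^{1/[k:\Q]})$.  Modulo $\p$, the coordinate
vectors of points of $T$ miss at least a proportion $\omega_\p/2$ of
$\F_\p^{N+1}$.  Now apply the large sieve~\cite[\S12.1 and
\S13.4]{Serre}.
\end{proof}

Choose a finite set $S$ of primes, with ring of $S$-integers $\OO$,
and an open subscheme $\UU \subset \P^N_\OO$ extending $U$.  After
enlarging $S$, we may assume that $f$ extends to a smooth projective
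morphism over $\UU$, and that $\UU$ is the complement of a relative
normal crossings divisor in a smooth projective $\OO$-scheme.

Since $k$ has characteristic zero, a lisse $\Q_\ell$-sheaf
$\mathcal{F}$ on $\UU[1/\ell]$ is tame along this divisor.  Its higher
direct images with compact supports on $\Spec \OO[1/\ell]$ are
therefore lisse~\cite[4.7.1]{Katz}.  So, for $\p \notin S$ not
dividing $\ell$, there are isomorphisms
\begin{equation} \label{eq:spec}
\HH^i_c(U_{\kb}, \mathcal{F}) \cong
\HH^i_c(\UU_{\bar{\F}_\p}, \mathcal{F}) ,
\end{equation}
the left side is unramified at $\p$, and the actions of Frobenius
agree.

\begin{lemma} \label{lem:count}
Let $Z \to \UU[1/\ell]$ be finite \'etale of degree $m$, and let
$\p \notin S$ not divide $\ell$.  The Galois action on the components
of $Z_{\kb}$ is unramified at $\p$.  If Frobenius at $\p$ fixes $c$ of
these components, then
\[
\# Z(\F_\p) = c q^N + O(m q^{N-1/2}) .
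\]
\end{lemma}

\begin{proof}
Apply~\eqref{eq:spec} to the direct image of $\Q_\ell$.  In degree
$2N$ we get the permutation representation on the components, twisted
by $\Q_\ell(-N)$.  In lower degrees the eigenvalues of Frobenius have
absolute value at most $q^{N-1/2}$, by Deligne~\cite{WeilII}.  The
space $U(\CC)$ is homotopy equivalent to a finite complex, so the
Betti numbers of $Z(\CC)$ have sum $O(m)$.  By Poincar\'e duality the
same holds with compact supports.  The trace formula gives the result.
\end{proof}

The image of $\Gamma$ is dense in the kernel of $\Pi \to \Gal(\kb/k)$.
It follows that
\begin{equation} \label{eq:inv}
A^\Pi = A^\Gamma \cap A^{G_t} .
\end{equation}
It also follows that $\Pi$ preserves $\Lambda^\Gamma \otimes \Z_\ell$,
so that $V \otimes \Z_\ell$ defines a lisse sheaf on $\UU[1/\ell]$.
Let $\Gamma_\ell \subset \Pi_\ell$ be the images of $\Gamma$ and $\Pi$
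in $\GL(V/\ell V)$; the first is normal in the second.

By Deligne~\cite[4.2.6 and 4.2.9]{HodgeII}, the action of $\Gamma$ on
$\Lambda \otimes \Q$ is semisimple, and the identity component of its
Zariski closure is a semisimple group.  In particular $V^\Gamma = 0$.
As $\Gamma$ is finitely generated, we can fix $\ell_0$ such that, for
$\ell > \ell_0$, we have $(V/\ell V)^\Gamma = 0$ and the integral
cohomology of the fibres has no $\ell$-torsion.

\begin{lemma} \label{lem:thin}
For each $\ell$, the points for which $\ell$ is exceptional form a
thin set.  If $\ell > \ell_0$ is exceptional for $t$, then $G_t$ fixes
a non-zero vector of $V/\ell V$.
\end{lemma}

\begin{proof}
The group $A\{\ell\}$ has finite $\ell$-torsion, so its subgroup
$D = A\{\ell\}^\Pi$ has $D/\ell D$ finite.  Let $R \subset D$ be a set
of representatives.  Then
\[
\Omega = \{ y \in A\{\ell\} \setminus D : \ell y \in R \}
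\]
is a finite $\Pi$-set without fixed points.  Suppose that $G_t$ fixes
$x \in A\{\ell\} \setminus D$.  Replacing $x$ by a multiple, we can
arrange that $\ell x \in D$.  Subtracting an element of $D$, we can
then arrange that $x \in \Omega$.  So $t$ lifts to the finite \'etale
cover of $U$ defined by $\Omega$.  This cover has no section, which
proves the first claim.

For $\ell > \ell_0$ we have
$A\{\ell\} = \Lambda \otimes \Q_\ell/\Z_\ell$.  By~\eqref{eq:inv}, the
element $x$ is not in $\Lambda^\Gamma \otimes \Q_\ell/\Z_\ell$.  Its
image in $V \otimes \Q_\ell/\Z_\ell$ is therefore non-zero, and some
multiple of that image has order $\ell$.
\end{proof}

\begin{lemma} \label{lem:out}
The order of $\Out(\Gamma_\ell)$ is bounded independently of $\ell$.
\end{lemma}

\begin{proof}
We may assume that $\ell$ is large.  Let $\mathbf{G}$ be the Zariski
closure of the image of $\Gamma$ in $\GL(V)$, and let $\Sigma$ be the
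subgroup of $\mathbf{G}(\F_\ell)$ generated by the elements of order
$\ell$.  Nori's theorem~\cite[Theorem~5.1]{Nori} says that
$\Sigma \subset \Gamma_\ell \subset \mathbf{G}(\F_\ell)$.  In
particular, $\Sigma$ is characteristic in $\Gamma_\ell$.

As $\mathbf{G}^\circ$ is semisimple, $\Sigma$ is the image of the
$\F_\ell$-points of its simply connected cover.  So $\Sigma$ is
perfect, its index in $\Gamma_\ell$ is bounded, and its centre $Z$ has
bounded order.  The quotient $\Sigma/Z$ is a product of boundedly many
simple groups of Lie type, of bounded rank, over extensions of
$\F_\ell$ of bounded degree.  The outer automorphisms of such a simple
group are generated by diagonal, field and graph automorphisms, so
$\Out(\Sigma/Z)$ has bounded order.

An automorphism of a perfect group is determined by its action modulo
the centre.  Hence $|\Aut \Sigma| \ll |\Sigma/Z|$.  An automorphism of
$\Gamma_\ell$ which is trivial on both $\Sigma$ and
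$\Gamma_\ell/\Sigma$ is given by a cocycle
$\Gamma_\ell/\Sigma \to Z$, and there are boundedly many of these.
Therefore $|\Aut \Gamma_\ell| \ll |\Sigma/Z|$.  On the other hand,
$\Gamma_\ell$ has at least $|\Sigma/Z|$ inner automorphisms.
\end{proof}

\begin{lemma} \label{lem:uniform}
There is a constant $C$ such that every prime $\ell$ is exceptional
for only $O(\ell^C B^{N+1/2} \log B)$ points $t \in U(k)$ with
$H(t) \le B$.
\end{lemma}

\begin{remark}
This holds for every family~\eqref{eq:family}.  The index of
$\Gamma_\ell$ in $\Pi_\ell$ need not be bounded, so we cannot afford
to sieve only by primes whose Frobenius is trivial in
$\Pi_\ell/\Gamma_\ell$.
\end{remark}

\begin{proof}
A thin set has $O(B^{N+1/2} \log B)$ points of height at most $B$, by
the theorem of Cohen and Serre~\cite[\S13.1]{Serre}.  This deals with
$\ell \le \ell_0$, so let $\ell > \ell_0$.  We may also assume that
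$B$ exceeds any fixed power of $\ell$, since otherwise the estimate is
trivial for large $C$.

Conjugation defines a homomorphism
\[
\Gal(\kb/k) \to \Pi_\ell/\Gamma_\ell \to \Out(\Gamma_\ell) .
\]
Let $k_\ell$ be the fixed field of its kernel.  This field has bounded
degree by Lemma~\ref{lem:out}.  It is unramified over $k$ away from
$S$ and $\ell$, by Lemma~\ref{lem:count} applied to the cover with
group $\Pi_\ell$.  Its discriminant is therefore $\ell^{O(1)}$ in
absolute value.

We use the following consequence of the Chebotarev theorem of Thorner
and Zaman~\cite{TZ}, together with Stark's bound for an exceptional
zero.  For Galois extensions $L/k$ of bounded degree, with absolute
discriminant $D_L$, there is a constant $C_1$ such that at least
$(2D_L)^{-C_1} x/\log x$ primes of norm at most $x$ split completely
in $L$ whenever $x \ge (2D_L)^{C_1}$.  Hence the number of primes of
norm at most $B^{1/2}$ splitting completely in $k_\ell$ is
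\begin{equation} \label{eq:split}
\gg \ell^{-C_2} B^{1/2} / \log B
\end{equation}
for some constant $C_2$.

Suppose that $\ell$ is exceptional for $t$.  Then $G_t$ fixes some
non-zero $v \in V/\ell V$, and the $\Pi$-orbit $\Omega$ of $v$ is a
single $\Gamma$-orbit.  Its size $m$ satisfies $2 \le m \le \ell^b$.
The corresponding cover $Z \to \UU[1/\ell]$ has geometrically
connected generic fibre, and $t$ lifts to $Z(k)$.  There are at most
$\ell^b$ such orbits, so it is enough to fix one and count the image
of $Z(k)$.

Let $\p \notin S$ be prime to $\ell$ and split completely in $k_\ell$.
Its Frobenius in $\Pi_\ell/\Gamma_\ell$ is represented by an element
$\sigma$ commuting with $\Gamma_\ell$.  We claim that $\sigma$
preserves some $\Gamma_\ell$-orbit in $\Omega \times \Omega$ other
than the diagonal.  If $\sigma$ acts trivially on $\Omega$, any such
orbit will do.  Otherwise the graph
$\{ (w,\sigma w) : w \in \Omega \}$ is one.  So Frobenius fixes at
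least two geometric components of $Z \times_\UU Z$.

For $\tau \in \UU(\F_\p)$, let $\nu(\tau)$ be the number of points of
$Z(\F_\p)$ above $\tau$, and let $n_0$ be the number of $\tau$ with
$\nu(\tau)=0$.  Following Cameron and Cohen~\cite{CaCo}, observe that
$(\nu-1)(\nu-m)$ equals $m$ when $\nu=0$ and is otherwise at most
zero.  Lemma~\ref{lem:count}, applied to $Z \times_\UU Z$, to $Z$ and
to the trivial cover, now gives
\begin{align*}
m n_0 \ge \sum_\tau (\nu(\tau)-1)(\nu(\tau)-m)
&\ge \big( 2 - (m+1) + m \big) q^N - O(m^2 q^{N-1/2}) \\
&= q^N - O(m^2 q^{N-1/2}) .
\end{align*}
Thus $n_0 \ge q^N/2m$, unless $q = O(\ell^{4b})$.

A point in the image of $Z(k)$ cannot reduce to any of these $n_0$
points, because $Z$ is finite over $\UU[1/\ell]$.  We have discarded
only $O(\ell^{4b})$ primes, which does not affect~\eqref{eq:split}.
Apply Lemma~\ref{lem:sieve} with $\omega_\p = 1/2m$, keeping only the
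terms in which $\mathfrak{a}$ is prime.  It shows that the image of
$Z(k)$ has $O(\ell^{b+C_2} B^{N+1/2} \log B)$ points of height at most
$B$.
\end{proof}

We now turn to bounding the exceptional primes.  For $\p \notin S$ and
$\tau \in \UU(\F_\p)$, write $F_\tau$ for the geometric Frobenius at
$\tau$.

\begin{lemma} \label{lem:integer}
For $\ell \neq p$, the number
\[
a(\tau) = q^b \det( 1 - F_\tau \mid V \otimes \Q_\ell )
\]
is a rational integer independent of $\ell$, and
$|a(\tau)| \le (2q)^b$.
\end{lemma}

\begin{proof}
By the Weil conjectures, the characteristic polynomial of $F_\tau$ on
$\Lambda \otimes \Q_\ell$ is rational and independent of $\ell$.  Its
roots have the form $\alpha/q$, where $\alpha$ is an algebraic integer
all of whose conjugates have absolute value $q$.

We show that the factor coming from $\Lambda^\Gamma \otimes \Q_\ell$
is also rational and independent of $\ell$.  Put
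$\mathcal{F} = R^2 f_* \Q_\ell(1)$.  By semisimplicity, the invariants
of $\Gamma$ map isomorphically to the coinvariants.
So~\eqref{eq:spec} identifies $\Lambda^\Gamma \otimes \Q_\ell(-N)$
with $\HH^{2N}_c(\UU_{\bar{\F}_\p},\mathcal{F})$, compatibly with
Frobenius.  This space is pure of weight $2N$, whereas the groups
$\HH^i_c$ with $i<2N$ have smaller weights~\cite{WeilII}.  Its
eigenvalues, with multiplicity, are therefore exactly the reciprocal
poles of weight $2N$ of the $L$-function of $\mathcal{F}$ on
$\UU_{\F_\p}$.  The Euler product shows that this $L$-function has
rational coefficients independent of $\ell$, which proves the claim.

It follows that $a(\tau)$ is rational and independent of $\ell$.  It
is a product of $b$ algebraic integers $q-\alpha$, each of absolute
value at most $2q$.
\end{proof}

\begin{lemma} \label{lem:bound1}
Assume condition~\textup{(\ref{it:mon})} of Theorem~\ref{thm:main},
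and let $\eta, \epsilon > 0$.  For all but $O(B^{N+1/2+\epsilon})$
points $t$ with $H(t) \le B$, every exceptional prime is $O(B^\eta)$.
\end{lemma}

\begin{proof}
If $b=0$, this follows from Lemma~\ref{lem:thin}, so let $b \ge 1$.
Choose $\gamma \in \Gamma$ with $\det(1-\gamma \mid V) \neq 0$, and
fix a prime $\lambda$ not dividing this determinant.  A positive
proportion $\delta$ of the elements of $\Gamma_\lambda$ then fix no
non-zero vector of $V/\lambda V$.  Let $k'/k$ be the extension with
group $\Pi_\lambda/\Gamma_\lambda$, and let $\p \notin S$ be prime to
$\lambda$ and split completely in $k'$.

For $g \in \Pi_\lambda$, let $\nu(g)$ be the number of vectors which
it fixes.  The average of $\nu^i$ over $\Gamma_\lambda$ is the number
of $\Gamma$-orbits on $(V/\lambda V)^i$.  Lemma~\ref{lem:count},
applied to the cover defined by this set, gives
\[
\sum_{\tau \in \UU(\F_\p)} \nu(F_\tau)^i
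= \frac{q^N}{|\Gamma_\lambda|} \sum_{g \in \Gamma_\lambda} \nu(g)^i
+ O(q^{N-1/2}) \qquad (0 \le i \le b) .
\]
Since $\nu$ takes values in $\{1,\lambda,\dots,\lambda^b\}$, the
indicator function of $\nu=1$ is a fixed polynomial in $\nu$ of degree
$b$.  So $\nu(F_\tau)=1$ for $\delta q^N + O(q^{N-1/2})$ points
$\tau$.  At these points $a(\tau)$ is a $\lambda$-adic unit.  Hence
$a(\tau) \neq 0$ for at least $\delta q^N/2$ points, once $q$ is
large.

Choose a positive integer $r$ with $b/(2r) \le \eta$.  For large $B$,
there are $\gg B^{1/(2r)}/\log B$ primes $\p$ as above with
$q \le B^{1/(2r)}$.  Apply Lemma~\ref{lem:sieve}, keeping the products
of $r$ distinct primes.  It shows that all but
$O(B^{N+1/2} (\log B)^r)$ points $t$ reduce, at one or more of these
primes, to a point $\tau \in \UU(\F_\p)$ with $a(\tau) \neq 0$.

Let $\ell > \ell_0$ be exceptional for such a $t$.  If $\ell \neq p$,
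then $F_\tau$ fixes a non-zero vector of $V/\ell V$ by
Lemma~\ref{lem:thin}, and so $\ell$ divides $a(\tau)$.  Whether or not
$\ell = p$, we obtain $\ell \le (2q)^b \ll B^\eta$.
\end{proof}

\begin{lemma} \label{lem:bound2}
Suppose that the fibres of $f$ are K3 surfaces.  There is a constant
$\kappa$ such that, for every $t \in U(k)$, the image of $A^{G_t}$ in
$\Br \Xb_t$ is killed by a positive integer
$M_t \ll (\log 2H(t))^\kappa$.  If $2$ is not exceptional for $t$,
then every exceptional prime $\ell > 19$ divides $M_t$.
\end{lemma}

\begin{remark}
Lemma~\ref{lem:bound1} does not cover this case.  For the Kummer
surfaces of $E_t \times E_t$, with $E_t$ the Legendre curve, $\Gamma$
acts on $V \otimes \Q$ through the symmetric square of
$\mathrm{SL}_2$.  So every element has a fixed vector.
\end{remark}

\begin{proof}
We rely on two results.  Let $h$ be the class of a relatively ample
line bundle, put $e = h \cdot h$, and let
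$P \subset R^2 f_* \Z(1)$ be the orthogonal complement of $h$.
\begin{itemize}
\item The Kuga--Satake construction~\cite{DeligneK3},
  \cite[\S\S4--5]{MP} gives a finite \'etale cover $U' \to U$, a
  polarised abelian scheme $g \colon J \to U'$, and an embedding
  $\iota \colon P \to \End(R^1 g_* \Z)$ of variations of Hodge
  structure on $U'(\CC)$.  For each $n$, the reduction of $\iota$
  modulo $n$ comes from a morphism of \'etale sheaves on $U'$.
\item Let $J_0$ be an abelian variety over a number field $K$, with
  Faltings height $h_F(J_0)$.  Masser and W\"ustholz~\cite{MW} give a
  positive integer $M \ll \max(1,h_F(J_0))^\kappa$ which, for every
  $n$, kills the cokernel of
  $\End_K J_0 \to \End_{\Gal(\bar{K}/K)} J_0[n]$.  The constants depend
  only on $\dim J_0$ and $[K:\Q]$.
\end{itemize}
Polarisable rational variations of Hodge structure form a semisimple
category.  So there is a morphism of variations
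$\rho \colon \End(R^1 g_* \Z) \to P$ such that $\rho\iota$ is
multiplication by a positive integer $c$.

Given $t$, choose a point $t' \in U'(\kb)$ above it.  Its field of
definition $K$ has bounded degree.  We have
$h_F(J_{t'}) \ll \log 2H(t)$, as follows.  Zarhin's trick maps $U'$ to
a moduli space of principally polarised abelian varieties.  There the
Faltings height is bounded above by a linear function of a logarithmic
Weil height~\cite[\S3]{Faltings}.  The Weil height of the image of
$t'$ is $O(\log 2H(t))$, because $U' \to U$ is finite.  Let $M$ be the
integer attached to $J_{t'}$ over $K$, and put $M_t = ceM$.

Identify $\Lambda$ with the cohomology of $X_t(\CC)$, so that
$A = \Lambda \otimes \Q/\Z$ and
$\Br \Xb_t = (\Lambda / \Pic \Xb_t) \otimes \Q/\Z$.  Suppose that
$x \in \Lambda$ is $G_t$-invariant modulo $n$.  Then
$x' = ex - (x \cdot h)h$ gives a Galois-invariant element of $P/nP$.
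So $M\iota(x')$ is congruent modulo $n$ to the class $\phi$ of an
endomorphism of $J_{t'}$.  Applying $\rho$ gives
$cMx' \equiv \rho(\phi) \pmod{n\Lambda}$.  Now $\rho(\phi)$ is an
integral Hodge class, and so lies in $\Pic \Xb_t$.  Hence
$M_t x \in \Pic \Xb_t + n\Lambda$, which is the first assertion.

For the second, let $L = (\Pic \Xb_t)^{G_t}$.  If $2$ is not
exceptional, then $\Gamma$ fixes $L \otimes \Q_2/\Z_2$ pointwise, and
so $L \subset \Lambda^\Gamma$.  The lattice $\Pic \Xb_t$ has rank at
most $20$, so the finite group through which $G_t$ acts on it has no
element of prime order greater than $19$.  For $\ell > 19$ not
dividing $M_t$, we therefore have
\[
A\{\ell\}^{G_t} = (\Pic \Xb_t \otimes \Q_\ell/\Z_\ell)^{G_t}
= L \otimes \Q_\ell/\Z_\ell \subset A^\Gamma .
\]
By~\eqref{eq:inv}, such an $\ell$ is not exceptional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\epsilon > 0$, and choose $\eta > 0$ with $(C+1)\eta < \epsilon$,
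where $C$ is as in Lemma~\ref{lem:uniform}.  After removing
$O(B^{N+1/2+\epsilon})$ of the points of height at most $B$, we may
assume that all exceptional primes are $O(B^\eta)$.  In
case~(\ref{it:mon}) this is Lemma~\ref{lem:bound1}.  In
case~(\ref{it:k3}) we remove the points for which $2$ is exceptional
and use Lemma~\ref{lem:bound2}.  Summing the estimate of
Lemma~\ref{lem:uniform} over $\ell \ll B^\eta$ finishes the proof.
\end{proof}

\section{The Brauer groups of the fibres} \label{sec:br}

Let $Y \subset \P^N_k$ be as in Theorem~\ref{thm:lef}.  Take $U$ to be
the open subset of the dual projective space consisting of hyperplanes
transverse to $Y$, and $f$ to be the family of hyperplane sections.

\begin{lemma} \label{lem:pencil}
This family satisfies condition~\textup{(\ref{it:mon})} of
Theorem~\ref{thm:main}.  Moreover, $A^\Gamma$ is the image of
$\HH^2(\Yb,\mu)$, and $\Lambda^\Gamma \otimes \Q$ is the image of
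$\HH^2(Y(\CC),\Q(1))$.
\end{lemma}

\begin{proof}
We work with complex points, and take $u$ on a Lefschetz pencil, with
fibre $X$.  The following facts are classical~\cite{Lamotke}.  The map
$\HH_2(X,\Z) \to \HH_2(Y,\Z)$ is surjective, and its kernel is
generated by the vanishing cycles.  Each vanishing cycle $\delta$ has
$\delta \cdot \delta = -2$, and some element of $\Gamma$ acts by the
reflection $T_\delta(a) = a + (a \cdot \delta)\delta$.  The
intersection form is non-degenerate on the $\Q$-span $W$ of the
vanishing cycles, by the hard Lefschetz theorem.

Classes restricted from $Y$ are invariant.  Conversely, regard
$x \in A^\Gamma$ as a homomorphism $\HH_2(X,\Z) \to \Q/\Z(1)$.  Then
$(a \cdot \delta)\, x(\delta) = 0$ for all $a$.  Since
$\delta \cdot \delta = -2$, the class $\delta$ is primitive in the
unimodular lattice $\HH_2(X,\Z)/\text{torsion}$, so we can take
$a \cdot \delta = 1$.  Thus $x$ kills every vanishing cycle, and
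factors through $\HH_2(Y,\Z)$.  The same argument applies with
rational coefficients.  It identifies $\Lambda^\Gamma \otimes \Q$ with
$W^\perp$, and hence $V \otimes \Q$ with $W$.

Choose vanishing cycles $\delta_1,\dots,\delta_b$ forming a basis of
$W$, and write $T_i$ for their reflections.  A standard argument from
the theory of reflection groups shows that $T_1 \cdots T_b$ has no
non-zero fixed vector in $W$.  Indeed, if it fixes $w$, then
\[
T_1 w - w = T_2 \cdots T_b w - w .
\]
The left side is a multiple of $\delta_1$, and the right side lies in
the span of $\delta_2,\dots,\delta_b$.  So both vanish.  By induction
$w$ is orthogonal to every $\delta_i$, and therefore $w=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lef}]
The complement of $U$ is thin.  By Theorem~\ref{thm:main} and
Lemma~\ref{lem:pencil}, it is therefore enough to treat $X = X_t$ with
$A^{G_t} = A^\Pi$.

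Let $j \colon Y \setminus X \to Y$ be the inclusion.  Its source is a
smooth affine threefold, so $\HH^i(\Yb, j_! \mu) = 0$ for $i \le 2$.
By the Hochschild--Serre spectral sequence, $\HH^2(Y, j_! \mu) = 0$,
and $\HH^3(Y, j_! \mu)$ injects into $\HH^3(\Yb, j_! \mu)$.  This
gives an exact sequence
\[
0 \to \HH^2(Y,\mu) \to \HH^2(X,\mu) \to \HH^3(\Yb, j_! \mu) .
\]
The last map factors through $A^{G_t}$, which by
Lemma~\ref{lem:pencil} lies in the image of $\HH^2(\Yb,\mu)$.  So that
map is zero, and $\HH^2(Y,\mu) \cong \HH^2(X,\mu)$.
By~\eqref{eq:kummer}, the map $\Br Y \to \Br X$ is surjective, with
kernel $Q \otimes \Q/\Z$, where $Q$ is the cokernel of
$\Pic Y \to \Pic X$.

It remains to see that $Q$ is a torsion group.  Let $D \in \Pic X$.
The image of $D \otimes \Q/\Z$ in $A$ is fixed by $G_t$, hence by
$\Gamma$, so the class of $D$ lies in $\Lambda^\Gamma$.  By
Lemma~\ref{lem:pencil} it is the restriction of a rational class on
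$Y(\CC)$.  This is a Hodge class, because restriction is an injective
morphism of Hodge structures, and so it is algebraic.  Since also
$\Pic^0 \Yb \cong \Pic^0 \Xb$, a positive multiple of $D$ extends to
$Y_K$ for some finite extension $K/k$.  Taking the norm to $k$ shows
that a positive multiple of $D$ extends to $Y$.

For the last assertion, take $Y = \P^3_k$ in its Veronese embedding of
degree $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:k3}]
Let $X = X_t$ be any rational fibre.  By~\eqref{eq:kummer}, the group
$\Br X / \Br_1 X$ lies in the image of $A^{G_t}$ in $\Br \Xb$.  The
latter group is a sum of at most $21$ copies of $\Q/\Z$, so
Lemma~\ref{lem:bound2} gives $|\Br X / \Br_1 X| \le M_t^{21}$.  The
group $\Br_1 X / \Br_0 X$ embeds in $\HH^1(k, \Pic \Xb)$.  This has
bounded order, because finite groups of automorphisms of a lattice of
rank at most $20$ have bounded order.  Hence
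\begin{equation} \label{eq:polylog}
|\Br X_t / \Br_0 X_t| \ll (\log 2H(t))^{21\kappa} .
\end{equation}

We have $\HH^1(\Xb,\mu) = 0$ and
$\HH^3(k,\mu) = \HH^3(k,\kb^\times) = 0$.  So the Hochschild--Serre
spectral sequence gives an exact sequence
\[
\Br k \to \HH^2(X,\mu) \to A^{G_t} \to 0 .
\]
Comparing with~\eqref{eq:kummer}, we see that $\Br X / \Br_0 X$ is the
quotient of $A^{G_t}$ by the image of $\Pic X \otimes \Q/\Z$.  This
image is divisible, and has finite index by~\eqref{eq:polylog}.  It is
therefore the maximal divisible subgroup.

Theorem~\ref{thm:main} now shows that
$\Br X_t / \Br_0 X_t \cong \Delta$ for almost all $t$, and in
particular that $\Delta$ is finite.  By~\eqref{eq:polylog}, the
remaining $t$ contribute $O(B^{N+1/2+\epsilon})$ to the sum in the
theorem, with a constant depending on $s$.
\end{proof}

\section{A counterexample} \label{sec:eg}

One might hope to replace the hyperplane sections in
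Theorem~\ref{thm:lef} by the members of any ample linear system
without base points.  One might also hope that the group $\Delta$ of
Theorem~\ref{thm:k3} is the Brauer group of the generic fibre modulo
constants.  Known calculations for diagonal quartics show that both
statements fail.

\begin{proposition}
Let $k = \Q$, and consider the family
\[
a_0 x_0^4 + a_1 x_1^4 + a_2 x_2^4 + a_3 x_3^4 = 0
\]
over the open set $a_0 a_1 a_2 a_3 \neq 0$ in $\P^3$.  Then $\Delta$
has order $2$.  In particular, $\Br \P^3_\Q \to \Br X_t$ fails to be
surjective for almost all $t$.  Nevertheless, the generic fibre has
only constant Brauer classes.
\end{proposition}

\begin{proof}
Put $r_i = a_i/a_0$, and let $E$ be the subgroup of
$\Q^\times/(\Q^\times)^4$ generated by $-1$, $4$, $r_1$, $r_2$ and
$r_3$.  If $|E| = 256$, then $\Br_1 X_t / \Br_0 X_t$ has order $2$, by
Bright~\cite[Lemma~2.2]{Bright11}.  If $E$ contains none of $2$, $3$
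and $5$, then $\Br X_t = \Br_1 X_t$, by Ieronymou, Skorobogatov and
Zarhin~\cite[Corollary~3.3]{ISZ}.

Both conditions hold when $-1, 2, 3, 5, r_1, r_2, r_3$ are independent
modulo squares, and this is so outside a thin set.
Theorem~\ref{thm:k3} then gives $|\Delta| = 2$.  The statement about
the generic fibre is a case of a theorem of Gvirtz-Chen and
Skorobogatov~\cite[Theorem~1.5]{GS}; see also~\cite{Santens}.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{thm:k3} used the vanishing of
$\HH^3(k,\mu)$.  The corresponding group for the function field of $U$
need not vanish, so an element of $A^\Pi$ can lift to every rational
fibre without lifting to the generic one.
\end{remark}

\end{document}
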